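\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\boldsymbol{\Pi}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\begin{abstract}
We prove an algebraicity theorem for the critical values of Rankin--Selberg $L$-functions for $\GL_n\times\GL_m$ over any number field whose Galois closure over a totally real subfield is solvable. The two cuspidal representations are regular algebraic and otherwise arbitrary. There is no hypothesis of interlacing, spacing of weights, self-duality or nonvanishing. The only restriction on the ranks is that $nm$ be even when the field is totally real. Up to an algebraic number, each critical value is a power of $2\pi i$ times a monomial in periods, each attached to one representation and one archimedean place. This generalizes a theorem of Raghuram for $\GL_n\times\GL_{n-1}$ over $\Q$. We also prove that the vanishing of central values is Galois invariant, and we prove the cross-ratio formula of Chen and the twisting formula of Blasius and Panchishkin in this setting.
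\end{abstract}

\title[Critical values of Rankin--Selberg $L$-functions]{On the critical values of Rankin--Selberg $L$-functions over solvable extensions of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67 (11F70, 11F75, 22E55)}
\maketitle
\tableofcontents

\section{Introduction and statements of theorems}

Let $F$ be a number field with ad\`ele ring $\A$, and let $\Pi$ and $\Sigma$ be regular algebraic cuspidal representations of $\GL_n(\A)$ and $\GL_m(\A)$. Raghuram \cite[Theorem 1.1]{Rag10} expressed a critical value of the finite part $L_f(s,\Pi\times\Sigma)$ of their $L$-function through a period of $\Pi$, a period of $\Sigma$, a Gauss sum and an archimedean constant. He assumed that $F=\Q$, that $m=n-1$, that the highest weights interlace, and that an archimedean integral is nonzero. We prove a formula of this kind for all weights and all critical points, with periods that factor over the archimedean places. See Theorem~\ref{thm:main}.

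The field $F$ may be any \emph{solvable} field, by which we mean that its Galois closure over some totally real subfield $F_0$ is a solvable extension of $F_0$. This covers totally real fields, CM fields, their solvable extensions, and all extensions of degree at most four of a totally real field. The ranks are arbitrary, except that \emph{we always assume $nm$ even when $F$ is totally real}.

The statement requires some notation. We call $\Pi$ regular algebraic if $\Pi\otimes|\cdot|^{(n-1)/2}$ is so in the sense of Clozel \cite{Clo}. Then $\Pi$ has integer exponents $a_{\tau,1}>\dots>a_{\tau,n}$ at each embedding $\tau:F\to\C$, and the critical points are integers. Write $a'_{\tau,j}$ for the exponents of $\Sigma$. Let $F_1$ be the largest subfield of $F$ that is totally real or CM. We speak of the \emph{real case} or the \emph{CM case} accordingly. Fix an embedding $\tau_v$ for each archimedean place $v$. For a critical point $s$, put
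\[
i(v,j)=\#\{k : a_{\tau_v,k}+a'_{\tau_v,j}+s\ge1\}.
\]
Let $x_{v,i}$ be the number of $j$ with $i(v,j)=i$, where $1\le j\le m$ in the CM case and $1\le j\le m/2$ in the real case. In the real case with $m$ odd, the parameter of $\Sigma_v|\cdot|^s$ at a real place has a unique one-dimensional summand $t\mapsto t^a\,\mathrm{sgn}(t)^e$. Its \emph{signature} is $\epsilon_v=(-1)^e$, and we put $\epsilon_v=+$ at complex places. We then set $x_{v,\epsilon_v}=1$ and $x_{v,-\epsilon_v}=0$. In all other cases $x_{v,\pm}=0$. We call $x$ the \emph{position} of $\Sigma|\cdot|^s$ relative to $\Pi$. Let $y$ be the position of $\Pi|\cdot|^s$ relative to $\Sigma$, and let $F^{\rm gal}\subset\C$ be the Galois closure of $F$ over $\Q$.

\begin{thm}\label{thm:main}
Let $F$ be solvable. To each regular algebraic cuspidal representation $\Pi$ of $\GL_n(\A)$ one can attach nonzero complex numbers $p_{v,i}(\Pi)$, for $v\mid\infty$ and $i\in\{0,\dots,n,+,-\}$, with the following property. Put $p(\Pi,x)=\prod_{v,i}p_{v,i}(\Pi)^{x_{v,i}}$ and $d=nm[F:\Q]/2$. For all $\Pi$ and $\Sigma$, every critical point $s$, and every $\sigma\in\Aut(\C/F^{\rm gal})$,
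\[
\sigma\left(\frac{L_f(s,\Pi\times\Sigma)}{(2\pi i)^{sd}\,p(\Pi,x)\,p(\Sigma,y)}\right)
=\frac{L_f(s,\Pi^\sigma\times\Sigma^\sigma)}{(2\pi i)^{sd}\,p(\Pi^\sigma,x)\,p(\Sigma^\sigma,y)}.
\]
In particular, the quotient lies in the compositum of $F^{\rm gal}$ and the rationality fields of $\Pi$ and $\Sigma$.
\end{thm}

The same finitely many periods of $\Pi$ serve for every $m$ and every $\Sigma$, and no archimedean constant remains. This is the shape that Deligne's conjecture \cite{Del} predicts, by the calculations of Yoshida \cite{Yos01} and Harris--Lin \cite{HL}.

The theorem of \cite{Rag10} builds on Kazhdan--Mazur--Schmidt \cite{KMS} and Mahnkopf \cite{Mah}. Its archimedean hypothesis was proved by Sun \cite{Sun}. It was extended to number fields in \cite{Rag16,LLS}, and there is a version for $\GL_n\times\GL_n$ in \cite{JLLS}. These results all need a balanced pair of weights. For general ranks, Harder and Raghuram \cite{HR} treat ratios of successive critical values. Chen \cite{Chen} separates the dependence on $\Pi$ and $\Sigma$ when $F=\Q$, $nm$ is even and the joint weight is $6$-regular. Over CM fields, Lin \cite{Lin} and Grobner--Harris--Lin \cite{GHL} treat conjugate self-dual representations, with regularity or nonvanishing hypotheses. From these works we take the idea of enlarging a pair to a balanced one by isobaric sums, and from \cite{Chen} the use of cross ratios. We add two ingredients.

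\begin{enumerate}
\item We allow \emph{both} representations in the theorem of \cite{Rag10} to be isobaric (Theorem~\ref{thm:eis}). This reaches pairs whose only critical point is the centre.
\item When two exponents of $\Pi$ are consecutive, any enlargement introduces auxiliary central values. The nonvanishing of some central twist of $\Pi$ by a character is an open problem for large $n$. We twist instead by a representation $\Theta$ of large odd rank, having one exponent $0$ and all others huge (Theorem~\ref{thm:nv}). The huge exponents are then enclosed by characters whose $L$-values are not central.
\end{enumerate}

Here is an outline of the proof. The Rankin--Selberg integral of two Eisenstein series diverges, but it converges for vectors whose constant terms vanish along $\GL_N$. For such vectors it is a period in relative cohomology, and so it is Galois equivariant. We apply this to sums containing $\Pi$ and $\Sigma$. It follows that, for $\Pi$ and $\Pi'$ with the same archimedean component, the ratio $L_f(0,\Pi\times\Sigma)/L_f(0,\Pi'\times\Sigma)$ depends up to algebraic factors only on the position of $\Sigma$, and multiplicatively so. Taking $\Pi'$ to be built from Hecke characters, where Deligne's conjecture is known, gives Theorem~\ref{thm:main}.

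The real case has two further difficulties. Two representations of even rank need not fit into any balanced pair, and for these we use constant terms of Eisenstein classes. The factorization over the real places is obtained from quadratic extensions of mixed signature. For Hilbert modular forms that factorization is a conjecture of Shimura, for which see Yoshida \cite{Yos95}.

Our second theorem is equivariant under all of $\Aut(\C)$.

\begin{thm}\label{thm:cross}
Let $F$ be solvable, let $s$ be critical for $\Pi\times\Sigma$, and let $\sigma\in\Aut(\C)$.
\begin{enumerate}
\item $L_f(s,\Pi\times\Sigma)=0$ if and only if $L_f(s,\Pi^\sigma\times\Sigma^\sigma)=0$.
\item Let $\Pi',\Sigma'$ be cuspidal with $\Pi'_\infty\simeq\Pi_\infty$ and $\Sigma'_\infty\simeq\Sigma_\infty$. If its denominator is nonzero, then $\sigma$ maps
\[
\frac{L_f(s,\Pi\times\Sigma)\,L_f(s,\Pi'\times\Sigma')}{L_f(s,\Pi\times\Sigma')\,L_f(s,\Pi'\times\Sigma)}
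\]
to the same expression for $\Pi^\sigma,\Pi'^\sigma,\Sigma^\sigma,\Sigma'^\sigma$.
\end{enumerate}
\end{thm}

Part (1) is predicted by \cite[Conjecture 2.7]{Del}; Clozel and Kret \cite{CK} study it for self-dual representations over totally real fields. For $F=\Q$, part (2) is Chen's cross-ratio conjecture for regular algebraic cuspidal representations with $nm$ even. Our last theorem extends \cite[Theorem 1.2]{Rag10}.

\begin{thm}\label{thm:twist}
Let $F$ be totally real and let $\xi$ be a Hecke character of finite order, trivial at infinity, with Gauss sum $\mathcal G(\xi)$ as in \cite{Rag10,Rag16}. If $s$ is critical and $L_f(s,\Pi\times\Sigma)\ne0$, then
\[
\frac{L_f(s,\Pi\times\Sigma\otimes\xi)}{\mathcal G(\xi)^{nm/2}\,L_f(s,\Pi\times\Sigma)}
\]
is $\Aut(\C)$-equivariant.
\end{thm}

We do not treat fields that are not solvable, nor two odd ranks over a totally real field. We also do not identify the periods of a general $\Pi$ with those of a motive. See \S\ref{sec:remarks}.

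\section{Notations, conventions, and preliminaries}

\subsection{Types}
Let $\psi$ be the standard character of $F\backslash\A$, and write $[G]=G(F)\backslash G(\A)$. In the real case we fix an imaginary quadratic field $K$. We fix a solvable Galois extension $F'$ of $F_0$ containing $F$, and containing $K$ in the real case.

A regular algebraic cuspidal $\Pi$ has a \emph{weight} $w\in\Z$, such that its parameter at $\tau$ restricts on $\C^\times$ to $\bigoplus_k z^{a_{\tau,k}}\bar z^{\,w-a_{\tau,k}}$. Its \emph{type} $A$ consists of the sets of points
\[
A_\tau=\{(a_{\tau,k},\,w-a_{\tau,k})\}\subset\Z^2,
\]
together with the signature in the real case with $n$ odd. The type determines $\Pi_\infty$. The set $A_{\bar\tau}$ is the mirror image of $A_\tau$ in the diagonal.

For $\sigma\in\Aut(\C)$ there is a cuspidal $\Pi^\sigma$ whose Satake parameters are the $\sigma$-conjugates of those of $\Pi$. It has the same weight and signature, and it has the points $A_{\sigma^{-1}\tau}$ at $\tau$ \cite{Clo}. Purity for all these conjugates shows that $A_\tau$ is fixed by the product of any two complex conjugations. Hence $A_\tau$ depends only on $\tau|_{F_1}$, and in the real case it is symmetric. In our normalization the local Langlands correspondence, and so the local $L$-factors, commute with $\sigma$ \cite{Hen}.

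A \emph{family} is a finite collection of regular algebraic cuspidal representations. We write families and their types additively, and put
\[
L(\bP,\bS)=\prod_{\Pi\in\bP,\ \Sigma\in\bS}L_f(0,\Pi\times\Sigma).
\]
A \emph{block} is a family whose members have one weight and whose points are distinct at each $\tau$. We identify it with its isobaric sum, whose local components are irreducible induced representations. Put $\Sigma^*=\Sigma^\vee|\cdot|$.

Throughout \S\S\ref{sec:eis}--\ref{sec:general} we fix $\sigma\in\Aut(\C)$. When both values are nonzero, we put
\[
a(\bP,\bS)=\sigma\bigl(L(\bP,\bS)\bigr)\big/L(\bP^\sigma,\bS^\sigma).
\]

\subsection{Chains}
Say that $(a,b)$ precedes $(a',b')$ if $a>a'$ and $b<b'$. A totally ordered set of distinct points is a \emph{chain}. Given a pair of types $(A,B)$, colour the points of $A_\tau$ \emph{black}, and colour the points $(\frac12,\frac12)-p$, for $p\in B_\tau$, \emph{white}. Between two points of one colour in a chain there is always a point of the other colour. The pair \emph{alternates} if at each $\tau$ its points form a chain with alternating colours and black ends. The black points divide a chain into gaps, and the position of $B$ records which gaps contain its white points.

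\begin{lemma}\label{lem:crit}
Let $\Pi,\Sigma$ be blocks of weights $w,w'$.
\begin{enumerate}
\item The point $0$ is critical if and only if the black and white points form a chain at each $\tau$. We then call the pair \emph{critical}. In this case $L(\Pi,\Sigma)$ is finite. It is nonzero unless $w+w'=1$, when we call the pair \emph{central}.
\item If the pair is critical and $w+w'\ge2$, then $(\Pi,\Sigma|\cdot|^{-1})$ is critical with the same numbers $i(v,j)$, and the points of $\Pi+\Sigma^*$ form a chain.
\item If the points of $\Pi+\Sigma^*$ form a chain, then $(\Pi,\Sigma)$ is critical. Each white point of $\Sigma$ then lies in the same gap of $\Pi$ as the corresponding point of $\Sigma^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
A character $z^p\bar z^q$ is critical at $0$ exactly when $\max(p,q)\ge1$ and $\min(p,q)\le0$. All the assertions about chains follow from this. A pole would require a member of $\Sigma$ to be $\Pi_i^\vee$ or $\Pi_i^*$ for a member $\Pi_i$ of $\Pi$, and this is not critical. In the unitary normalization the value is taken at $(w+w')/2$. So its nonvanishing follows from \cite{Sha} and the functional equation.
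\end{proof}

\subsection{Elementary representations}
In the CM case, an \emph{elementary} representation is an algebraic Hecke character of $F$. In the real case it is either such a character, which we call \emph{diagonal}, or a regular representation of $\GL_2$ induced from an algebraic Hecke character of $FK$. The type of a block is a sum of elementary types of the same weight.

Any pure infinity type of a CM field belongs to a Hecke character, which can be taken unramified at a given finite set of places. So the points of a nondiagonal elementary type of given weight can be prescribed independently at the places of $F_1$. (In the CM case we count every elementary type as nondiagonal.) A diagonal type has the same point at all places, and any signature.

\section{A nonvanishing theorem}\label{sec:nv}

\begin{thm}\label{thm:nv}
Let $\mathcal X$ be a finite set of unitary cuspidal representations of general linear groups over the solvable field $F$. Let $R>0$, and let $S_0$ be a finite set of finite places whose residue characteristics are unramified in $F'$. There is a regular algebraic cuspidal $\Theta$ over $F$ with the following properties.
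\begin{enumerate}
\item Its rank is odd, and is bounded in terms of $F'$ and the sum of the ranks in $\mathcal X$.
\item It has weight $0$, has signature $+$ at all real places, and is unramified at $S_0$.
\item Its exponents at $\tau$ depend only on $\tau|_{F_0}$, are symmetric about $0$, and differ from one another by more than $R$.
\item $L_f(1/2,X\times\Theta)\ne0$ for all $X\in\mathcal X$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: reduction to $F=F_0$.} Over $F_0$ we shall find $\Theta=\Theta_1\otimes\xi$, with $\xi$ of finite order and $\Theta_1$ self-dual with trivial central character. Apply this to the constituents of the representations obtained from $\mathcal X$ by base change to $F'$ and induction to $F_0$ \cite{AC}.

The base change of $\Theta_1$ to $F'$ is cuspidal. Otherwise, at some cyclic step, it would split into an odd number $\ell>1$ of conjugate constituents of odd rank. Duality would fix one of them, and hence all. Each would then have the exponent $0$, contrary to regularity.

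Now consider a self-dual cuspidal representation of odd rank with trivial central character, invariant under a cyclic Galois group of prime order $\ell$. It has $\ell$ descents, which are twists of one another. Exactly one of them is self-dual with trivial central character. For $\ell=2$ the central character singles it out, and for odd $\ell$ it is the unique fixed point of duality. By this uniqueness and induction, $\Theta_{1,F'}$ descends to such a representation $\Theta_{1,F}$ over $F$. The signature of a representation of this kind depends only on its rank. So $\Theta_{1,F}\otimes(\xi\circ N_{F/F_0})$ satisfies (1)--(3). The central values over $F'$ are nonzero. At each cyclic step the $L$-function above is a product of twists of the one below, all holomorphic at $1/2$. This gives (4).

\emph{Step 2: local components.} Let $F=F_0$ and $\mathcal X=\{\rho_1,\dots,\rho_l\}$. After adding a character, we may assume that the sum $k$ of the ranks is even. After twisting by one character of finite order, trivial at infinity and unramified at $S_0$, we may assume that $\rho_i\not\simeq\rho_j^\vee$ for all $i,j$. Put $\rho=\boxplus\rho_i$ and $G=\mathrm{Sp}_{2k}$. Let $P=MU$ be the Siegel parabolic, $Q\subset M$ the mirabolic subgroup, and $N$ the standard maximal unipotent subgroup. Let $\omega$ be the Weil representation of the metaplectic group. Let $I$ be unitarily induced from $\rho$, with the Weil factor that cancels the one in $\omega|_M$.

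Up to that factor, $\omega_v|_P$ is induced from a character of $QU$. Moreover $\rho_v|_Q$ contains the representation induced from a generic character \cite{JS}. By induction in stages,
\begin{equation}\label{eq:mackey}
\omega_v\,\widehat\otimes\,I_v\ \supset\ L^2\bigl(N(F_v)\backslash G(F_v),\psi_N\bigr)
\end{equation}
for a generic character $\psi_N$. The right side contains the $\psi_N$-generic member of each discrete packet at a real place \cite[Chapter 15]{Wal}. It has nonzero spherical vectors at each finite place. At a place $v_0\notin S_0$ of odd residue characteristic where $\psi$ is unramified, it contains a supercuspidal representation of depth zero.

Put $S=\{v\mid\infty\}\cup S_0\cup\{v_0\}$. We get $f=\otimes_{v\in S}f_v$ acting nontrivially on $\omega_S\widehat\otimes I_S$, where
\begin{itemize}
\item $f_v$ is the spherical idempotent for $v\in S_0$;
\item $f_{v_0}$ is a supercuspidal matrix coefficient;
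\item for $v\mid\infty$, $f_v$ is a $K$-finite matrix coefficient of a discrete series whose parameter is as regular as we please.
\end{itemize}
By \cite{Mil}, we can make the last functions and their derivatives decay faster than any given power of $\|g\|$.

\emph{Step 3: a cusp form.} Choose an irreducible summand $\omega'$ of $\omega$ on which the theta series $\theta$ is injective and such that $f$ acts nontrivially on $\omega'_S\widehat\otimes I_S$. This is possible, because the parity condition can be met at a place outside $S$. The Eisenstein series $E$ attached to $I$ is holomorphic at the unitary point. It is injective there, because the $\rho_i$ and $\rho_j^\vee$ are all distinct. The growth exponents of $\theta$ and $E$ do not depend on the vectors. So for very regular $f_\infty$ the integral
\[
\Phi(x,y)=\int_{G(F_S)}f(g)\,\theta(xg)\,E(yg)\,dg
\]
converges. Pairing with compactly supported $K$-finite functions of $x$ and $y$ produces all $K$-finite matrix coefficients of the operator $f$. So $\Phi\ne0$ for suitable vectors.

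The function $\Phi$ is left $G(F)$-invariant in each variable. By weak approximation, $\Phi(xh,x)\ne0$ for some $x$ and some $h$ with trivial components in $S$. (This use of weak approximation goes back to Harris and Li \cite{HLi}.) Translating $\theta$ by $h$, we may assume that $\varphi(x)=\Phi(x,x)$ is nonzero. It is an automorphic form on $G$, and it is cuspidal because of $f_{v_0}$. Writing out $\langle\varphi,\varphi\rangle\neq0$, we find a cuspidal representation $\pi$ and $\varphi'\in\pi$ with
\begin{equation}\label{eq:period}
\int_{[G]}\varphi'\,\theta\,E\ne0.
\end{equation}
This $\pi$ is unramified at $S_0$, and its archimedean components are very regular discrete series.

\emph{Step 4: the $L$-value.} With the Eisenstein series $E(s)$ in place of $E=E(0)$, \eqref{eq:period} is the integral of \cite{GPS,GRS}. Its unfolding uses only the cuspidality of $\varphi'$. The zero term of $\theta$ drops out, and the remaining Fourier coefficient of $\varphi'$ along $U$ is cuspidal on $Q$. So $\pi$ is generic. For a large finite set $T$ of places, the integral is
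\[
\frac{L^T(s+1/2,\pi\times\rho)}{L^T(2s+1,\rho,\mathrm{Sym}^2)}
\]
times a finite sum of products of local integrals over $T$.

By \cite{CKPSS}, $\pi$ transfers to an isobaric sum of self-dual cuspidal representations of total rank $2k+1$. These are regular algebraic, so they are tempered \cite{Car}, and hence $\pi$ is tempered \cite[\S10]{CKPSS}. Let $\delta$ be the modular character of the Borel subgroup. On the torus, a Whittaker function of $\pi_v$ is $O(\delta^{1/2})$ up to logarithms, and it decays rapidly outside the cone $|a_1|\ll\dots\ll|a_k|\ll1$. On that cone, the other two factors of the local integrand together are $O(\delta^{1/2}|\det a|^{1/2+\mathrm{Re}\,s-\vartheta})$ with $\vartheta<1/2$, as $\rho_v$ is unitary and generic. So the local integrals converge near $s=0$.

The denominator does not vanish at $s=0$ \cite{Sha}. Therefore $L^T(1/2,\pi\times\rho)\ne0$. Let $\Theta$ be the unique constituent of odd rank of the transfer, multiplied by the twisting character of Step 2. It satisfies (1)--(4), the signature being $(-1)^k=+$. A self-dual representation of odd rank is a quadratic twist of one with trivial central character. So $\Theta$ has the form required in Step 1.
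\end{proof}

\section{Rankin--Selberg $L$-functions for $\GL_{N+1}\times\GL_N$}\label{sec:eis}

In this section $F$ is any number field.

\subsection{The periods}
Let $X_n=\GL_n(F)\backslash\GL_n(\A)/K_\infty^0$, where $K_\infty^0$ is the identity component of the standard maximal compact subgroup. Put $b_n=r_1\lfloor n^2/4\rfloor+r_2n(n-1)/2$, where $r_1,r_2$ count the real and complex places.

Let $\bP$ be a family of total rank $n$ whose points form a chain at each $\tau$. Let $\pi$ be induced from its members, in order of decreasing weight, and twisted by $|\cdot|^c$ with $c\in\frac{n-1}2+\Z$. The chain condition says that $\pi_\infty$ is an irreducible generic cohomological representation; see \cite{JLS}. Let $V$ be the coefficient module for which it has cohomology. That cohomology starts in degree $b_n$, where each character $\epsilon$ of $\pi_0(\GL_n(F_\infty))$ occurs at most once. If $n$ is even, all $\epsilon$ occur. If $n$ is odd, only one does, and it depends only on $n$, $c$ and the signature. A subscript $\fm$ denotes the generalized eigenspace for the Hecke eigenvalues of $\pi$.

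\begin{lemma}\label{lem:franke}
We have $H^q(X_n,V)_\fm=0$ for $q<b_n$. Eisenstein series give an isomorphism
\[
H^{b_n}(\mathfrak g,K_\infty^0;\pi_\infty\otimes V)\otimes\pi_f\ \simeq\ H^{b_n}(X_n,V)_\fm .
\]
\end{lemma}

\begin{proof}
By \cite[Theorem 18]{Fr} and \cite{JS}, the right side is computed by the automorphic forms with cuspidal support $\bP$. By the chain condition, no two members differ by a real power of $|\cdot|$. So the Eisenstein series are holomorphic at our point, and no residual representation occurs \cite{MW89}. By \cite[Theorem 14]{Fr}, their derivatives identify this space of forms with the representation induced from $\bigotimes\Pi_i$ tensored with polynomials on the split centre of the Levi subgroup. By \cite[III.3.3]{BW}, its cohomology and that of $\pi$ begin in the same degree and agree there.
\end{proof}

For each type and each $\epsilon$ that occurs, fix a Whittaker functional on $\pi_\infty$ and a generator of the $\epsilon$-part of its bottom cohomology. A class $c$ in the $\epsilon$-part of $H^{b_n}(X_n,V)_\fm$ then has a Whittaker function $W_c$ on $\GL_n(\A_f)$. The map $c\mapsto W_c$ is nonzero, by Shahidi's formula \cite{Sha}.

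Let $t_\sigma\in\widehat\Z^\times$ be the value of the cyclotomic character at $\sigma$. As in \cite{Rag10}, put ${}^\sigma W(g)=\sigma\bigl(W(\mathrm{diag}(t_\sigma^{1-n},\dots,t_\sigma^{-1},1)g)\bigr)$. Now $\sigma$ acts on singular cohomology, and $\pi_f$ has a unique Whittaker functional up to scalars. So there is $u(\pi,\epsilon)\in\C^\times$ with
\begin{equation}\label{eq:u}
{}^\sigma W_c=u(\pi,\epsilon)\,W_{\sigma c}\qquad\text{for all }c.
\end{equation}
For cuspidal $\pi$, this is the cocycle that defines the period of \cite{Rag10}. We write $u(\bP,\epsilon)$ for the twist $c=(1-n)/2$.

\subsection{The main identity}
Let $\bP$ and $\bS$ be families of ranks $N+1$ and $N$ whose types alternate. Put $G=\GL_{N+1}\times\GL_N$, with $H=\GL_N$ embedded diagonally. Let $\pi=\pi_1\otimes\pi_2$ be attached to $\bP$ and $\bS$ with the twists $-N/2$ and $(N-1)/2$. Then $L_f(1/2,\pi_1\times\pi_2)=L(\bP,\bS)$. Alternation is the interlacing of the highest weights, so the coefficient module $V$ of $\pi$ has a nonzero $H$-invariant functional.

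Call nonempty subfamilies $I\subset\bP$ and $J\subset\bS$ of equal rank \emph{resonant} if the product $\omega_I\omega_J$ of their central characters is unramified at every finite place. We assume the following.

\begin{itemize}
\item[(G)] To each resonant $(I,J)$ and each $e\in\{0,1\}$ one can attach a finite place $v$ such that $\pi_v$ is irreducible and $J_v\not\simeq I_v^\vee|\cdot|^e$, all these places being distinct.
\end{itemize}

\begin{thm}\label{thm:eis}
There are signs $\epsilon,\eta$, depending only on $N$ and the signature of the family of odd rank, such that
\[
\sigma\bigl(L(\bP,\bS)\bigr)=c\;u(\bP,\epsilon)^{-1}\,u'(\bS,\eta)\;L(\bP^\sigma,\bS^\sigma).
\]
Here $c\ne0$ depends only on $\sigma$ and the types, and $u'(\bS,\eta)\ne0$ depends only on $\sigma$, $\bS$ and $\eta$.
\end{thm}

Regularized integrals of this kind are due to Ichino and Yamana \cite{IY}; see also Zydor \cite{Zyd}. We use the same parabolic subgroups, and the unfolding in Step 5 follows \cite{IY,BCZ}.

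\begin{proof}
For $1\le i\le N$ consider the cocharacters $\lambda_{i,+}=(1^i,0^{N-i})$ and $\lambda_{i,-}=(0^{N-i},(-1)^i)$ of $H$. Each such $\lambda$ defines a parabolic subgroup $P_\lambda$ of $G$ with abelian unipotent radical $N_\lambda$. A set $\Delta$ of them is a \emph{face} if $i+j\le N$ whenever $\lambda_{i,+},\lambda_{j,-}\in\Delta$. Then $P_\Delta=\bigcap_{\lambda\in\Delta}P_\lambda$ is parabolic, and its radical $N_\Delta$ is generated by the $N_\lambda$. We put $P_\emptyset=G$.

Let $\phi$ be a left $N_\lambda(F)$-invariant function of uniform moderate growth. Integration by parts on $[N_\lambda]$ gives, for all $k$ and for $g_f$ in a compact set,
\begin{equation}\label{eq:decay}
|\phi(g)-\phi_{N_\lambda}(g)|\ll_k\|g\|^A\,\bigl\|\mathrm{Ad}(g_\infty^{-1})|_{\mathfrak n_\lambda}\bigr\|^k ,
\end{equation}
with $A$ independent of $k$; compare \cite[I.2.10]{MW}.

\emph{Step 1: choice of the vector.} Let $Z_v^\circ$ be the local Rankin--Selberg integral divided by its $L$-factor, evaluated at $1/2$. It is a nonzero $H(F_v)$-invariant functional on $\pi_v$ \cite{JPSS}. The constant term of an Eisenstein series along $P_{\lambda_{i,\pm}}$ is a sum of terms indexed by the subfamilies $(I,J)$ of rank $i$. The $(I,J)$-term carries $I\otimes J$ on the factor $\GL_i\times\GL_i$ of the Levi subgroup on which $\lambda_{i,\pm}$ is nontrivial.

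If $\omega_I\omega_J$ is ramified at $v$, this term vanishes for $g_v\in P_\lambda(F_v)H(F_v)$ as soon as the vector is $H(\mathcal O_v)$-invariant. To see this, use the Iwasawa decomposition of $H(F_v)$ and translate by $\lambda(\mathcal O_v^\times)$.

Suppose instead that $(I,J)$ is resonant. Let $v$ be the place given by (G), with $e=0$ for $\lambda_{i,+}$ and $e=1$ for $\lambda_{i,-}$. At $v$, the $(I,J)$-term factors through an isomorphism of $\pi_v$ with a representation induced from $P_\lambda$. Restriction of functions to $H(F_v)$ maps this onto a representation of $H(F_v)$ induced from $P_\lambda\cap H$. Let $\pi_v^0$ be the kernel. By Frobenius reciprocity, an invariant functional on $\pi_v/\pi_v^0$ would give $J_v\simeq I_v^\vee|\cdot|^e$. So $Z_v^\circ$ is nonzero on $\pi_v^0$.

Call $\phi\in\pi_f$ \emph{adapted} if it is $H(\widehat{\mathcal O})$-invariant and lies in $\pi_v^0$ at each place given by (G). Averaging over $H(\widehat{\mathcal O})$, we find an adapted $\phi$ with $Z_f^\circ(\phi)\ne0$. The conditions are preserved by $\sigma$. Let $S$ be a finite set of finite places containing those of (G) and those where $\phi$, $\pi$ or $\psi$ is ramified. For adapted $\phi$, the constant term along each $P_\lambda$ vanishes whenever $g_S\in P_\lambda(F_S)H(F_S)$.

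\emph{Step 2: relative cohomology.} Fix a neat level $K=K_SK^S$ fixing $\phi$, with $K^S$ hyperspecial. Put
\[
X_\Delta=P_\Delta(F)\backslash\{g\in G(\A):g_S\in P_\Delta(F_S)H(F_S)K_S\}/K_\infty^0K .
\]
There are maps $X_{\Delta'}\to X_\Delta$ for $\Delta\subset\Delta'$, and $X=X_\emptyset$ is the locally symmetric space of $G$. Let $\mathbb H^*$ be the cohomology of the total complex of cochains $\bigoplus_\Delta C^*(X_\Delta,V)[-|\Delta|]$. The Hecke algebra outside $S$ acts on it. Put $d_N=b_{N+1}+b_N$. We claim that
\begin{equation}\label{eq:inj}
\mathbb H^{d_N}_\fm\longrightarrow H^{d_N}(X,V)_\fm\quad\text{is injective.}
\end{equation}
It suffices to show that $H^q(X_\Delta,V)_\fm=0$ for $q<d_N$. Now $X_\Delta$ is a union of components of $P_\Delta(F)\backslash G(\A)/K_\infty^0K$. The cohomology of the latter is built, by parabolic induction, from the groups $H^p(X_M,H^r(\mathfrak n_\Delta,V))$, where $M$ is the Levi subgroup. By \cite{Fr,JS}, the system $\fm$ arises only by distributing the members of $\bP$ and $\bS$ among the factors $\GL_{n_k}$ of $M$.

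By Kostant's theorem, $r$ is then the number of inversions of the exponents, summed over $\tau$. By the chain condition, two points of the same colour in different factors give an inversion at exactly one of $\tau$ and $\bar\tau$, with the mirror pair used at $\bar\tau$. So $r=\frac12[F:\Q]\dim N_\Delta$. Lemma~\ref{lem:franke} gives $p\ge\sum b_{n_k}$. If $F$ has a real place, at most one $n_k$ is odd. Hence $p+r\ge d_N$, which proves \eqref{eq:inj}.

\emph{Step 3: the trace.} Let $Y=H(F)\backslash H(\A)/K^0_{H,\infty}(K\cap H(\A_f))$. It is an oriented manifold of dimension $d_N$. Let $\mu_1\ge\dots\ge\mu_N$ be the slopes of the canonical filtration of the metrized lattice given by a point of $Y$ \cite{Gra}. These are Lipschitz functions. We normalize them to equal, up to $O(1)$, the logarithms of the absolute values of the diagonal entries on a Siegel set. With $\mu_0=+\infty$ and $\mu_{N+1}=-\infty$, put
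\[
\delta_{i,+}=\mu_i-\max(\mu_{i+1},0),\qquad \delta_{i,-}=\min(\mu_{N-i},0)-\mu_{N-i+1}.
\]
For large $t$ let $U_\lambda(t)=\{\delta_\lambda>t\}$. The complement of the union of these sets is compact. An intersection of them is empty unless it is indexed by a face $\Delta$. In that case the canonical filtration lifts it to $X_\Delta$.

Pull back along these lifts, apply the invariant functional on $V$, and evaluate on the fundamental class of $Y$ relative to $\bigcup U_\lambda(t)$. This defines $\mathrm{tr}:\mathbb H^{d_N}\to\C$, independent of $t$. It is defined on singular cochains, so it commutes with $\sigma$.

Choose smooth $\varrho_\lambda$ with bounded differential, supported in $U_\lambda(t)$ and equal to $1$ on $U_\lambda(t+1)$. On a cocycle of differential forms, the usual \v Cech--de Rham formula reads
\begin{equation}\label{eq:trace}
\mathrm{tr}\bigl((\omega_\Delta)\bigr)=\sum_\Delta\pm\int_Y\prod_{\lambda\notin\Delta}(1-\varrho_\lambda)\bigwedge_{\lambda\in\Delta}d\varrho_\lambda\wedge\omega_\Delta ,
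\end{equation}
with the sign $+$ for $\Delta=\emptyset$.

\emph{Step 4: the trace is an integral.} Let $\mathcal K_\Delta$ be the complex of forms on $X_\Delta$ of uniform moderate growth with zero constant term along $N_\Delta$. We claim it is acyclic for $\Delta\ne\emptyset$. The averages over the $[N_\lambda]$, for $\lambda\in\Delta$, are commuting projectors whose product is the constant term. So it is enough to contract the forms with average zero over a single $[N_\lambda]$.

Expand such a form in the nontrivial characters $\chi$ of $[N_\lambda]$. Let $T_\chi$ be the vector field given at each point by the shortest vector tangent to the $N_\lambda(F_\infty)$-orbit on which $d\chi=2\pi i$. On the $\chi$-component, Cartan's formula gives $d\,\iota(T_\chi)+\iota(T_\chi)\,d=2\pi i+E_\chi$, with $E_\chi$ a nilpotent bundle endomorphism. So $\sum_\chi(2\pi i+E_\chi)^{-1}\iota(T_\chi)$ is a $P_\Delta(F)$-invariant contracting homotopy. It preserves uniform moderate growth, since $T_\chi$ and its derivatives are bounded by a fixed power of $\|g\|$ and the Fourier series converges rapidly. This proves the claim.

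Let $\omega$ be the Eisenstein form attached to an adapted $\phi$, and let $c$ be its class. By Step 1, $\omega$ restricts into each $\mathcal K_{\{\lambda\}}$. So it extends to a cocycle $(\omega_\Delta)$ with $\omega_\Delta\in\mathcal K_\Delta$ for $\Delta\neq\emptyset$. The extension is unique up to coboundary. Hence its class $\tilde c$ is a Hecke eigenvector, and by \eqref{eq:inj} it is the unique lift of $c$ to $\mathbb H_\fm^{d_N}$.

Since $\max_\lambda\delta_\lambda\ge\max_i|\mu_i|/N$, \eqref{eq:decay} shows that $\omega$ decreases rapidly on $Y$. A term of \eqref{eq:trace} with $\Delta\ne\emptyset$ is supported where all $|\mu_i|\ll t$ and $\delta_\lambda\ge t$ for $\lambda\in\Delta$. Applying \eqref{eq:decay} successively to the $\lambda\in\Delta$, we see that this term tends to $0$ as $t\to\infty$. Therefore $\mathrm{tr}(\tilde c)=\int_Y\omega$.

\emph{Step 5: unfolding.} Let $\Phi$ be one of the automorphic forms that are the components of $\omega$. For $1\le r\le N$, let $U_r\subset G$ be the unipotent radical of type $(r,1,\dots,1)$ in both factors. Let $\Phi_r$ be the Fourier coefficient of $\Phi$ along $U_r$ for the generic character $(\psi,\psi^{-1})$, and let $Q_r\subset\GL_r$ be the mirabolic subgroup. Put
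\[
Z_r(s)=\int_{Q_r(F)(U_r\cap H)(\A)\backslash H(\A)}\Phi_r(h)\,|\det h|^s\,dh,\qquad Z_{N+1}(s)=\int_{[H]}\Phi(h)\,|\det h|^s\,dh .
\]
The last integral is entire. We check that the others converge absolutely for $\mathrm{Re}\,s\gg0$.

Write $Z_r$ as the integral of a sum of Fourier coefficients over a Siegel set of $\GL_r\times\GL_1^{N-r}$. Let $\nu_1,\dots,\nu_N$ be the logarithms of the absolute values of the diagonal entries, and put $\nu_{N+1}=0$. The sum of the absolute values of the coefficients has polynomial growth. It decays rapidly as $\nu_j-\nu_{j+1}\to\infty$ for $j>r$, because the characters are generic. For $i\le r$, it decays rapidly as $\nu_i-\max_{j>i}\nu_j\to\infty$. This follows from \eqref{eq:decay} for $\lambda_{i,+}$, since $U_r\subset P_{\lambda_{i,+}}$. So the sum decays rapidly in $\max_j\nu_j$, up to a fixed polynomial factor. The factor $|\det h|^s$ takes care of negative $\nu_j$.

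To pass from $Z_{r+1}$ to $Z_r$, integrate over the radical of $Q_{r+1}$ when $r<N$, and take the Fourier expansion along the next column. The nontrivial characters give $Z_r$. The trivial one gives an integral of the constant term along $P_{\lambda_{r,+}}$ over points of $P_{\lambda_{r,+}}(\A)H(\A)$, which is zero by Step 1. Hence $Z_{N+1}=Z_1$, and $Z_1$ is the Euler product of the local Rankin--Selberg integrals. Continuing to $s=0$ gives
\begin{equation}\label{eq:identity}
\mathrm{tr}(\tilde c)=\kappa\cdot z_\infty\cdot Z_f^\circ(W_c)\cdot L(\bP,\bS).
\end{equation}
Here $\kappa\ne0$ depends only on the level and the measures, and $z_\infty$ is the archimedean modular symbol times the archimedean $L$-factor, which is finite. Jin, Liu and Sun \cite[Theorem 1.6(b)]{JLS} prove that this symbol is nonzero for all generic cohomological representations with interlacing weights, pure or not. It is invariant under $\pi_0(H(F_\infty))$. So it is nonzero for exactly one pair $(\epsilon,\eta)$, determined by $N$ and the sign on the factor of odd rank. We may absorb the irrational part of $\kappa$ into $z_\infty$.

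\emph{Step 6.} The class $\sigma c$ is adapted, and its lift is $\sigma\tilde c$ by \eqref{eq:inj}. The local integrals are power series whose coefficients are finite sums. A change of variable, as in \cite{Rag10}, gives $\sigma(Z_f^\circ(W))=\gamma\,Z_f^\circ({}^\sigma W)$, with $\gamma$ a value of the central character of $\pi_2^\sigma$ depending only on $t_\sigma$. Apply $\sigma$ to \eqref{eq:identity}, compare with \eqref{eq:identity} for $\sigma c$, and use \eqref{eq:u}.
\end{proof}

\subsection{Constant terms}
The next proposition is needed only in the real case, for two even ranks. Part (1) is a form of the period relation of \cite{Mah,GL,Chen}. For cuspidal representations over a totally real field, part (2) follows from \cite{HR}.

\begin{prop}\label{prop:const}
Let $\Pi,\Pi'$ be blocks of the same type, of even rank $n$ and weight $w$.
\begin{enumerate}
\item Let $\bB$ be a family with weights at most $w$, such that the points of $\Pi+\bB$ form a chain of length $N+1$. Then
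\[
\frac{u(\Pi'+\bB,\epsilon)}{u(\Pi+\bB,\epsilon)}=\beta\,\frac{a(\Pi,\bB^*)}{a(\Pi',\bB^*)},
\]
where $\beta$ depends only on $\sigma,\Pi,\Pi',N,\epsilon$.
\item Let $(\Pi,\Sigma)$ be critical, with $\Sigma$ cuspidal of even rank $m$ and of weight at least $4-w$. Then $a(\Pi,\Sigma)/a(\Pi,\Sigma|\cdot|^{-1})$ depends only on $\sigma$ and the types.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Induce in stages from the parabolic subgroup $P$ of type $(n,N+1-n)$. The unnormalized inducing data are $\pi'=\Pi|\cdot|^{(1-n)/2}$ and $\pi''=\bB|\cdot|^{-(N+n)/2}$. A section $f$ with values in the bottom cohomology of $\pi'\otimes\pi''$, of sign $(\epsilon,\epsilon)$, gives an Eisenstein class $E(f)$. Restrict $E(f)$ to the boundary stratum of $P$ and project to the Hecke eigenvalues of $\pi'\otimes\pi''$ on the Levi subgroup. This recovers $f$, up to a constant depending on the types, because the other summands of the constant term have other eigenvalues. Restriction and projection commute with $\sigma$. By Lemma~\ref{lem:franke}, $\sigma E(f)$ therefore equals $E(\sigma f)$ up to a constant depending only on $\sigma$ and the types.

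By \cite{Sha}, the Whittaker function of $E(f)$ is a product of Jacquet integrals over a finite set $S$, divided by $L^S(0,\Pi\times\bB^*)$. At finite $v\in S$, take $f_v$ with compact support in the open cell, so that the integral is a nonzero finite sum. It then commutes with $\sigma$, up to powers of the two central characters at $t_\sigma$, with exponents depending only on $n$ and $N$. The omitted local $L$-factors are finite, since they are evaluated at $\mathrm{Re}\,s\ge1$ in the unitary normalization, and they commute with $\sigma$. Thus
\[
u(\Pi+\bB,\epsilon)=c\,\gamma\,u(\pi',\epsilon)\,u(\pi'',\epsilon)\,a(\Pi,\bB^*)^{-1},
\]
where $c$ depends only on $\sigma$ and the types, and $\gamma$ is the factor from the central characters. Dividing by the same formula for $\Pi'$ gives (1).

(2) Take $\bB=\Sigma^*$, and restrict $E(f)$ to the stratum on which $\Sigma^*$ comes before $\Pi$. The result is the class of the intertwining operator applied to $f$. By Langlands' formula, this is $L^S(-1,\Pi\times\Sigma)/L^S(0,\Pi\times\Sigma)$ times the local operators. The archimedean operator is an isomorphism depending only on the types. For $f_v$ as above, the value of the local operator at the identity is a finite sum, which commutes with $\sigma$. The inducing data on the two strata differ by $|\cdot|^{-m}$ and $|\cdot|^{n}$. These even powers correspond to tensoring the coefficients with rational characters that are positive at infinity, and so they preserve both $\epsilon$ and the action of $\sigma$. Comparing the two restrictions gives (2).
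\end{proof}

\section{Rankin--Selberg $L$-functions for $\GL_n\times\GL_m$}\label{sec:general}

From now on $F$ is solvable.

\subsection{Auxiliary representations}
In each argument we fix a finite set $\mathcal P$ of blocks, called \emph{principal}. Choose a nonempty finite set $S_0$ of finite places where they are all unramified, with residue characteristics unramified in $F'$. Consider a critical pair of principal blocks, subfamilies $I,J$ of these of equal rank, and $e\in\{0,1\}$. Criticality gives $J\not\simeq I^\vee|\cdot|^e$. By \cite{JS}, we can arrange that $S_0$ contains, for each such choice, a separate place where $J_v\not\simeq I_v^\vee|\cdot|^e$.

We build a list of auxiliary cuspidal representations one at a time. The next member $\Psi$ is called \emph{new} if it satisfies the following.
\begin{itemize}
\item[(N1)] For $v\in S_0$, $\Psi_v$ is an unramified representation twisted by a character $\xi_v$. The conductor of $\xi_v^{\mathrm{rank}\,\Psi}$ is positive and exceeds those of the characters of all earlier members.
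\item[(N2)] $L(X,\Psi)\ne0$ whenever $X$ is principal or an earlier member and $(X,\Psi)$ is critical.
\end{itemize}

\begin{lemma}\label{lem:new}
Let $t$ be an elementary type.
\begin{enumerate}
\item If the weight of $t$ is sufficiently negative, compared with the weights already present, then some new elementary representation has type $t$.
\item For any large $R$ there is a new representation $\hat t$, of the same weight and signature as $t$, whose points at $\tau$ are
\[
p+(h,-h),\qquad p\in t_\tau,\ h\in H_\tau .
\]
Here $H_\tau$ is a symmetric set of integers containing $0$, any two differing by more than $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an elementary representation of type $t$, given by a character $\chi$ unramified above $S_0$. By the Grunwald--Wang theorem there is a character $\xi$ of $F$ of finite order, trivial at infinity, which is as ramified as we wish at $S_0$. For (1), twist by $\xi$; then (N2) holds by Lemma~\ref{lem:crit}.

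For (2), take $\Theta\otimes\chi\xi$, or $\mathrm{Ind}_{FK}^F(\Theta\otimes\chi)\otimes\xi$ if $\chi$ is a character of $FK$. Here $\Theta$ comes from Theorem~\ref{thm:nv} over $F$ or $FK$. We apply it to the unitary twists of the constituents of all $X\otimes\chi\xi$, after base change to $FK$ in the second case. The rank of $\Theta$ is bounded independently of $\xi$. So $\xi$ can be chosen first, in such a way that (N1) holds.
\end{proof}

We call $\hat t$ a \emph{thickening} of $t$, and its points with $h\ne0$ its \emph{far points}. These are far apart, with one exception. In the real case, the far points of a nondiagonal type come in \emph{pairs}, each a translate of $t_\tau$.

A family is \emph{admissible} if it consists of at most one principal block and of distinct members of the list. An alternating pair of admissible families with no auxiliary member in common satisfies (G). Indeed, by (N1), $\pi_v$ is irreducible for $v\in S_0$. Also by (N1), a pair $(I,J)$ involving an auxiliary member is not resonant, as one sees from the latest member involved.

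\subsection{Completions}
A finite collection of pairs of types is \emph{compatible} if the following hold at every $\tau$.
\begin{itemize}
\item Each pair forms a chain, and the sequence of colours is the same for all pairs.
\item If the $k$th and $(k+1)$th points have the same colour, then one fixed point of the other colour lies between them for all pairs.
\end{itemize}
In the real case we require in addition that each chain contain a diagonal point, with the same signature for all pairs. If there is none, we allow one common diagonal type to be added, and impose the conditions after adding it.

A critical pair is \emph{good} if it is compatible by itself. This can fail only in the real case with both ranks even. A central pair is always good, since then all points lie on one line $a+b=w$, and we can add $(w/2,w/2)$.

\begin{lemma}\label{lem:complete}
Given a compatible collection $(A^\alpha,B^\alpha)$, there are families $\bB,\bW$ of successively new representations such that every $(A^\alpha+\bB,B^\alpha+\bW)$ alternates. The total white rank $N$ can be any sufficiently large integer, whose parity in the real case is fixed by the colour of the diagonal point.
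\end{lemma}

\begin{proof}
In the real case we do everything symmetrically, and we begin with a thickening of the added diagonal type, if there is one. For each place $v$ of $F_1$ and each two neighbours of the same colour, choose an elementary type of the other colour. Let it have the given separating point at $v$, and points far beyond all existing ones at the other places. Add a thickening of it, with $R$ very large.

In the real case, separate each resulting pair of far points in the same way, by a point on the line through the pair. The types used in this second round are far from the diagonal at every place. So the pairs that they create are themselves widely separated.

All the weights used so far are known in advance. Fix $w_0$ as in Lemma~\ref{lem:new}(1). If the distances above are large enough, there is now a point of the other colour, belonging to weight $w_0$, between any two neighbours of the same colour. Insert such points. Then continue the chains outwards with points belonging to weight $w_0$, until they have black ends and length $2N+1$ at every place. The number of points of each colour added in this last round is the same at all places. So they can be grouped into elementary types, to which Lemma~\ref{lem:new}(1) applies.
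\end{proof}

\begin{prop}\label{prop:sep}
\begin{enumerate}
\item For a critical pair of blocks, $L(\Pi,\Sigma)=0$ if and only if $L(\Pi^\sigma,\Sigma^\sigma)=0$.
\item Let $\bP_\alpha$ and $\bS_\beta$ be finitely many admissible families, with no auxiliary member on both sides. Assume that the pairs $(\bP_\alpha,\bS_\beta)$ form a compatible collection. Then
\[
\sigma\bigl(L(\bP_\alpha,\bS_\beta)\bigr)=c_{\alpha\beta}\,u_\alpha v_\beta\,L(\bP_\alpha^\sigma,\bS_\beta^\sigma)
\]
with nonzero constants, where $c_{\alpha\beta}$ depends on $\alpha,\beta$ only through the types.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We may assume that the pair is central, hence good. Complete it by Lemma~\ref{lem:complete}. If $L(\Pi,\Sigma)\ne0$, then $L(\Pi+\bB,\Sigma+\bW)\ne0$ by (N2). By Theorem~\ref{thm:eis} the conjugate product is nonzero, and hence so is its factor $L(\Pi^\sigma,\Sigma^\sigma)$. For the converse, use $\sigma^{-1}$.

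(2) Apply Theorem~\ref{thm:eis} to $(\bP_\alpha+\bB,\bS_\beta+\bW)$. The signs do not depend on $\alpha,\beta$. By (N2) and (1), the numbers $a(\bP_\alpha,\bW)$, $a(\bB,\bS_\beta)$ and $a(\bB,\bW)$ are defined. Absorb them into $u_\alpha$ and $v_\beta$.
\end{proof}

To cancel the far points of a thickening $\hat t$, we use a family $C_t$ of new elementary representations from Lemma~\ref{lem:new}(1). It has one point for each far point of $\hat t$, at a distance from it that is small compared with $R$. For a pair of far points, we put the two points of $C_t$ on the outer sides of the pair, so that a point separating the pair also separates them. We call $(\hat t,C_t)$ a \emph{proxy} for $t$. Build proxies successively, with rapidly increasing $R$. Then the following is clear from the definition.
\begin{itemize}
\item[($*$)] A compatible collection stays compatible if we add to each of its members, in one fixed colour, either the far points of $\hat t$ or the points of $C_t$.
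\end{itemize}

\subsection{Dependence on the position}
Let $\Pi,\Pi'$ be blocks of the same type $A$, of rank $n$ and weight $w$. Write $x(\cdot)$ for the position relative to $A$. Let $\Lambda_A$ be the lattice generated by the $x(t)$, for $t$ elementary with $(A,t)$ critical. A \emph{test} is a cuspidal $\Psi$ such that $(\Pi,\Psi)$ is critical and $L(\Pi,\Psi)L(\Pi',\Psi)\ne0$. Put
\[
q(\Psi)=a(\Pi,\Psi)/a(\Pi',\Psi),
\]
and extend this multiplicatively to families of tests.

\begin{prop}\label{prop:q}
The positions of the tests generate $\Lambda_A$. There is a homomorphism $q(\Pi,\Pi';\cdot):\Lambda_A\to\C^\times$ with $q(\Psi)=q(\Pi,\Pi';x(\Psi))$ for every test $\Psi$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:sep}(2), two admissible families of tests have the same $q$ if the two pairs they form with $A$ are compatible.

Each position of a nondiagonal elementary type is taken by a \emph{standard} type, defined as follows. It has weight $1-w$. In a bounded gap its white point is adjacent to an end of that gap, in the real case the end further from the diagonal. In an unbounded gap it is adjacent to the black end. The gaps can be chosen independently at the places of $F_1$. In the real case with $n$ even, we also fix one white diagonal point in chain with $A$, and call the types with this point standard. Standard types are good. Since $x(t)=x(\hat t)-x(C_t)$, the positions of good tests generate $\Lambda_A$.

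\emph{Step 1: good tests.} It suffices to find, for any finite set of good tests, a homomorphism that fits them all. Make these tests principal, together with $\Pi$ and $\Pi'$. Choose proxies for the finitely many elementary types that occur below, and put $f(t)=q(\hat t)/q(C_t)$. By ($*$) we have three kinds of relation.

(a) If one of the given tests $\Psi$ has type $\sum t_j$, then $q(\Psi)=\prod f(t_j)$. To see this, compare $\Psi+\sum C_{t_j}$ with $\sum\hat t_j$.

(b) If $t$ is good and $t'$ is the standard type of the same position, then $f(t)=f(t')$. Here we compare $\hat t+C_{t'}$ with $\hat t'+C_t$. The compatibility of $(A,t)$ and $(A,t')$ is immediate, unless a diagonal point has to be added. In that case use one that serves for $t$. In the middle gap, $t'$ lies at least as far out as $t$ in both coordinates. So the diagonal point, and any point separating it from $t$, also serve for $t'$.

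(c) Let $t_1,t_2$ be nondiagonal of weight $1-w$, with $t_2$ lying beyond $t_1$ in an unbounded gap at every place. Let $t_3,t_4$ be obtained by exchanging their points at one place of $F_1$. Then $t_1+t_2=t_3+t_4$, and the same comparison gives $f(t_1)f(t_2)=f(t_3)f(t_4)$.

By (b) and (c), on nondiagonal types $f$ is a product, over the places of $F_1$, of functions of the gap. On diagonal types, $f$ is a function $f(\epsilon)$ of the signature, and we must factor it too.

Let $v_1\ne v_2$ be real places. Let $E/F$ be a quadratic extension whose character $\eta$ has sign $-$ exactly at $v_1$ and $v_2$. Then $E$ is solvable. Let $\chi,\chi'$ be characters of standard diagonal type, with signatures $\epsilon$ and $\epsilon^{(1)}$, where a superscript indicates the places at which the sign is changed. By Theorem~\ref{thm:nv} there is $\Theta$ such that $\Theta\chi$, $\Theta\chi\eta$, $\Theta\chi'$ and $\Theta\chi'\eta$ are all tests. The base changes of $\Theta\chi$ and $\Theta\chi'$ to $E$ have the same type. So Proposition~\ref{prop:sep}(2) over $E$, applied to $\Pi_E$ and $\Pi'_E$, gives
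\[
q(\Theta\chi)\,q(\Theta\chi\eta)=q(\Theta\chi')\,q(\Theta\chi'\eta).
\]
We may include all such tests in our finite set from the start. Then (a) and (b) give $f(\epsilon)f(\epsilon^{(1,2)})=f(\epsilon^{(1)})f(\epsilon^{(2)})$. Hence $f(\epsilon)$ is a product of functions of the single signs $\epsilon_v$. So $f$ extends to a homomorphism on $\Lambda_A$, and by (a) it fits the given tests.

We have thus defined $q(x)=q(\Pi,\Pi';x)$. It remains to treat a test $\Psi$ that is not good. We are then in the real case, both ranks are even, and the weight $w'$ of $\Psi$ satisfies $w+w'\ne1$.

\emph{Step 2: $w+w'\ge2$.} By Lemma~\ref{lem:crit}(2) and Proposition~\ref{prop:const}(2), we may assume that $w+w'\in\{2,3\}$. Then $\Psi^*$ has weight $w$ or $w-1$, and the points of $\Pi+\Psi^*$ form a black chain. We can add the diagonal point $(w_1/2,w_1/2)$, where $w_1=w$ if the two weights agree, and $w_1$ is the odd one otherwise.

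Complete this chain by families $\bB,\bW$. Complete $\Pi$ alone, with the same diagonal type and the same $N$, by families $\bB_0,\bW_0$. In the first round of Lemma~\ref{lem:complete} only white separating points are needed, and we take each on the line $a+b=\mathrm{const}$ through one of its neighbours. Then all members of $\bB$ and $\bB_0$ have weight at most $w$, and those of even rank have all their points beyond those of $A$. So the members of $\bB^*,\bB_0^*,\bW,\bW_0$ are good tests.

No resonant pairs occur, as the white families are auxiliary. Theorem~\ref{thm:eis} and Proposition~\ref{prop:const}(1) give
\[
q(\bW)=\beta\,q(\Psi)\,q(\bB^*),\qquad q(\bW_0)=\beta\,q(\bB_0^*),
\]
with the same $\beta$. In an alternating chain, each bounded gap of $A$ contains one more white point than black points, and each unbounded gap contains equally many. By Lemma~\ref{lem:crit}(3),
\[
x(\bW)-x(\Psi)-x(\bB^*)=x(\bW_0)-x(\bB_0^*).
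\]
Step 1 now gives $q(\Psi)=q(x(\Psi))$.

\emph{Step 3: $w+w'\le0$.} Use the functional equation. For rational Haar measures, a local constant at an integer commutes with $\sigma$, up to a value of the determinant character at $t_\sigma$ \cite[\S5]{Del}. For $\Pi\times\Psi$ that character is $\omega_\Pi^{\mathrm{rank}\,\Psi}\omega_\Psi^n$. So for every test,
\[
q(\Psi)=\gamma^{\mathrm{rank}\,\Psi}\,\frac{a(\Pi^\vee,\Psi^*)}{a(\Pi'^\vee,\Psi^*)},
\]
with $\gamma$ depending only on $\sigma,\Pi,\Pi'$. The rank of $\Psi$ and the position of $\Psi^*$ relative to $\Pi^\vee$ are linear functions of $x(\Psi)$. Apply Steps 1 and 2 to $\Pi^\vee,\Pi'^\vee$. They show that the right side is given by one homomorphism on $\Lambda_A$, both for good tests and for those with $w+w'\le0$. It agrees with $q$ on good tests, and so it equals $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Replace $\Sigma$ and $\Sigma'$ by their twists by $|\cdot|^s$. Part (1) is Proposition~\ref{prop:sep}(1). It settles part (2) when the numerator vanishes. Otherwise $\Sigma$ and $\Sigma'$ are tests with the same position, and Proposition~\ref{prop:q} applies.
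\end{proof}

The next proposition allows the mixed values to vanish.

\begin{prop}\label{prop:rel}
Let $\Pi,\Pi'$ be blocks of one type and $\Sigma,\Sigma'$ blocks of one type, forming a critical pair with positions $x,y$. If $L(\Pi,\Sigma)L(\Pi',\Sigma')\ne0$, then
\[
a(\Pi,\Sigma)=a(\Pi',\Sigma')\;q(\Pi,\Pi';x)\;q(\Sigma,\Sigma';y).
\]
\end{prop}

\begin{proof}
If the pair is not central, pass through $a(\Pi',\Sigma)$ and use Proposition~\ref{prop:q}. Suppose it is central, hence good. Write the two types as sums $\sum s_k$ and $\sum t_j$ of elementary types. Choose proxies, and put $D=\sum C_{s_k}$ and $C=\sum C_{t_j}$. By ($*$), Proposition~\ref{prop:sep}(2) applies to
\[
(\bP_1,\bP_2,\bP_3)=\Bigl(\Pi+D,\ \Pi'+D,\ \sum\hat s_k\Bigr),\quad (\bS_1,\bS_2,\bS_3)=\Bigl(\Sigma+C,\ \Sigma'+C,\ \sum\hat t_j\Bigr).
\]
The entries $(1,3)$ and $(2,3)$ give $u_1/u_2=q(\Pi,\Pi';x+x(C))$. The entries $(3,1)$ and $(3,2)$ give $v_1/v_2=q(\Sigma,\Sigma';y+y(D))$. The entries $(1,1)$ and $(2,2)$ give
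\[
\frac{u_1v_1}{u_2v_2}=\frac{a(\Pi,\Sigma)}{a(\Pi',\Sigma')}\;q(\Pi,\Pi';x(C))\;q(\Sigma,\Sigma';y(D)).
\]
The result follows.
\end{proof}

\subsection{Sums of elementary representations}
A \emph{model} is a block whose members are elementary. Each type of a block has a model $\Xi$. It has a motive $M(\Xi)$ over $F$, built from the motives of Hecke characters.

\begin{lemma}\label{lem:hecke}
Given a nondiagonal elementary type $t$ and finitely many elementary $X$ with $(X,t)$ critical, there is an elementary $\chi$ of type $t$ with $L(X,\chi)\ne0$ for all these $X$.
\end{lemma}

\begin{proof}
Let $E$ be $F$ in the CM case and $FK$ in the real case. Given critical Hecke characters $\eta_1,\dots,\eta_l$ of $E$, we need $\xi$ of finite order with $L_f(0,\eta_j\xi)\ne0$ for all $j$. Let $p$ split completely in $E^{\rm gal}$ and be prime to the conductors. Let $\Gamma_p\simeq\Z_p^r$ be the Galois group of the compositum of the $\Z_p$-extensions of $E$.

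The interpolation theorem of Kings and Sprang \cite{KS} gives measures $\mu_j$ on $\Gamma_p$ with the following property. Suppose an algebraic $\xi$ factors through $\Gamma_p$, and $\eta_j\xi$ is critical with the same CM type as $\eta_j$. Then $\int\xi\,d\mu_j$ is $L_f(0,\eta_j\xi)$ times periods and explicit local factors. A suitable power of any algebraic character factors through $\Gamma_p$. So we can choose $\xi$ for which this value is far from the centre. Then the value and the local factors are nonzero, and hence $\mu_j\ne0$. The Iwasawa algebra is a domain, so $\prod\mu_j\neq0$. A character of finite order that does not kill this product is the required $\xi$.
\end{proof}

From now on $\sigma\in\Gamma=\Aut(\C/F^{\rm gal})$, so $\sigma$ preserves types. The period calculation in the next lemma is that of \cite{Yos01,HL}.

\begin{lemma}\label{lem:motive}
For each model $\Xi$ of type $A$ there is a homomorphism $x\mapsto c(\Xi,x)$ from $\Lambda_A$ to $\C^\times$, defined up to elements of a field of coefficients, with the following property. Put $m_\sigma(\Xi,x)=\sigma(c(\Xi,x))/c(\Xi^\sigma,x)$, using conjugate bases for $\Xi^\sigma$. If $s$ is critical for a pair of models and $L_f(s,\Xi\times\Xi')\ne0$, then
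\[
a(\Xi,\Xi'|\cdot|^s)=\bigl(\sigma(2\pi i)/2\pi i\bigr)^{sd}\,m_\sigma(\Xi,x)\,m_\sigma(\Xi',y).
\]
\end{lemma}

\begin{proof}
The $L$-function is a product of critical Hecke $L$-functions of $F$ or $FK$. For these, Deligne's conjecture is a theorem of Blasius \cite{Bl86} and Kufner \cite{Kuf}. It remains to factor the period $c^+$ of $\mathrm{Res}_{F/\Q}(M\otimes M')(s)$, where $M=M(\Xi)$ and $M'=M(\Xi')$.

Take a coefficient field containing $F^{\rm gal}$, so that the de Rham realizations split according to $\tau$. Choose Hodge bases $e_{\tau,k}$ of the complexified Betti realizations of $M$, with $F_\infty e_{\tau,k}=e_{\bar\tau,n+1-k}$. The exception is the middle vector at a real place, on which $F_\infty$ acts by the signature. In the graded de Rham realization, $e_{\tau,k}$ is $\alpha_{\tau,k}$ times a rational vector. At a complex place, let $\delta_v$ be the determinant of the $e_{\tau,k}$ in a rational Betti basis. At a real place, let $\delta_v^\pm$ be the determinants of the resulting bases of the two eigenspaces of $F_\infty$, whose dimensions we call $n_v^\pm$. Use primes and $m_v^\pm$ for $M'$.

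Let $T$ be the set of the $d$ triples $(\tau,k,j)$ with $a_{\tau,k}+a'_{\tau,j}+s\ge1$. The vectors $(1+(-1)^sF_\infty)(e_{\tau,k}\otimes e'_{\tau,j})$, for $(\tau,k,j)\in T$, form a basis of the relevant eigenspace. In this basis, Deligne's comparison map is triangular, with determinant $(2\pi i)^{sd}\prod_T\alpha_{\tau,k}\alpha'_{\tau,j}$. Passing to a rational basis divides this by $\delta_v^m\delta_v'^n$ at a complex place. At a real place it divides it, up to a rational number, by
\[
\prod_{\epsilon\epsilon'=(-1)^s}(\delta_v^{\epsilon})^{m_v^{\epsilon'}}(\delta_v'^{\epsilon'})^{n_v^{\epsilon}} .
\]
The exponents of the quantities attached to $M$ are fixed linear functions of $x$, and likewise for $M'$ and $y$. This defines $c(\Xi,x)$. The same calculation holds for each conjugate under $\Gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
In the real case with even rank, call a model $\Xi$ \emph{suitable} if, for each signature, there is a diagonal character $\chi$ of that signature with $(\Xi,\chi)$ critical and $L(\Xi,\chi)\ne0$. In the other cases every model is suitable. Suitable models exist by Lemma~\ref{lem:hecke}, and their conjugates are suitable.

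We claim that, for suitable models of the same type,
\begin{equation}\label{eq:models}
q(\Xi_1,\Xi_2;x)=m_\sigma(\Xi_1,x)/m_\sigma(\Xi_2,x).
\end{equation}
By Lemma~\ref{lem:motive}, this holds whenever $x$ is the position of an elementary test for $\Xi_1,\Xi_2$. For a nondiagonal position, Lemma~\ref{lem:hecke} gives such a test. For a diagonal position, choose $\chi_1,\chi_2$ of that position with $L(\Xi_j,\chi_j)\ne0$. Then choose a third model $\Xi_3$ with $L(\Xi_3,\chi_1)L(\Xi_3,\chi_2)\ne0$. Now use
\[
q(\Xi_1,\Xi_2;x)=q(\Xi_1,\Xi_3;x)\,q(\Xi_3,\Xi_2;x).
\]
This transitivity holds for any three blocks of one type, because their common tests generate the lattice, by Lemma~\ref{lem:new}. This proves \eqref{eq:models}.

For a cuspidal $\Pi$ of type $A$, choose a suitable model $\Xi$ and put
\[
\alpha_\sigma(\Pi,x)=q(\Pi,\Xi;x)\,m_\sigma(\Xi,x).
\]
By \eqref{eq:models} and transitivity, this is independent of $\Xi$. Write $x$ in terms of positions of tests. Then $\alpha_\sigma(\Pi,x)=\sigma(z)/z^{(\sigma)}$, where $z$ is $c(\Xi,x)$ times a monomial in $L$-values, and $z^{(\sigma)}$ is the same expression in the conjugate data. It follows that
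\[
\alpha_{\sigma\sigma'}(\Pi,x)=\sigma\bigl(\alpha_{\sigma'}(\Pi,x)\bigr)\,\alpha_\sigma(\Pi^{\sigma'},x).
\]
Also $\alpha_\sigma(\Pi,x)=\sigma(z)/z$ for all $\sigma$ fixing a certain number field. Apply Hilbert's Theorem 90 to the stabilizer of $\Pi$ in $\Gamma$, and transport the result to the conjugates of $\Pi$. We obtain numbers $p(\Pi,x)\in\C^\times$ with
\[
\alpha_\sigma(\Pi,x)=\sigma(p(\Pi,x))/p(\Pi^\sigma,x)\qquad(\sigma\in\Gamma).
\]
Do this for a basis of $\Lambda_A$ and extend multiplicatively. As $\C^\times$ is divisible, the homomorphism $p(\Pi,\cdot)$ extends to all integer vectors $(x_{v,i})$. This defines the $p_{v,i}(\Pi)$.

Now let $s$ be critical for $\Pi\times\Sigma$. If the value is zero, the theorem follows from Theorem~\ref{thm:cross}(1). Otherwise, choose suitable models with $L_f(s,\Xi\times\Xi')\ne0$. This is possible by Lemma~\ref{lem:hecke}, if in the real case we choose a model of even rank last. Twisting the tests by $|\cdot|^s$ identifies the factor $q$ for $(\Sigma|\cdot|^s,\Xi'|\cdot|^s)$ at the position of $\Pi$ with $q(\Sigma,\Xi';y)$. Proposition~\ref{prop:rel} and Lemma~\ref{lem:motive} therefore give
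\[
a(\Pi,\Sigma|\cdot|^s)=\bigl(\sigma(2\pi i)/2\pi i\bigr)^{sd}\,\alpha_\sigma(\Pi,x)\,\alpha_\sigma(\Sigma,y).
\]
This is the assertion of the theorem. \qed

\section{Twisted $L$-functions}

\subsection{Proof of Theorem~\ref{thm:twist}}
Let $\sigma\in\Aut(\C)$. We may assume that $s=0$ and, by Theorem~\ref{thm:cross}(1), that the twisted value is nonzero. By Lemma~\ref{lem:hecke}, choose models with $L(\Xi,\Xi')L(\Xi,\Xi'\xi)\ne0$. Twisting by $\xi$ does not change types. So $q(\Sigma\xi,\Xi'\xi;y)=q(\Sigma,\Xi';y)$, and Proposition~\ref{prop:rel} gives
\[
a(\Pi,\Sigma\xi)/a(\Pi,\Sigma)=a(\Xi,\Xi'\xi)/a(\Xi,\Xi').
\]
It is therefore enough to prove the theorem for the models. For them it follows from Deligne's conjecture for Hecke characters and the formula of Blasius \cite{Bl97} and Panchishkin \cite{Pan}. That formula says that twisting $M(\Xi)\otimes M(\Xi')$ by $\xi$ multiplies its Deligne period by $\mathcal G(\xi)^{nm/2}$. \qed

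\subsection{Remarks on Deligne's conjecture}\label{sec:remarks}
For $F=\Q$ and interlacing weights with $m=n-1$, Theorem~\ref{thm:main} and \cite[Theorem 1.1]{Rag10} describe the same value. When it is nonzero, the product of periods, Gauss sum and archimedean constant in \cite{Rag10} is thus identified with our monomial.

Lemma~\ref{lem:motive} shows that this monomial has the form of a Deligne period. To deduce Deligne's conjecture itself, one would have to compare $p(\Pi,x)$ with the periods of a motive attached to $\Pi$. Such a motive is not known to exist in general.

Solvability of $F$ was used only in Theorem~\ref{thm:nv}. The argument would apply to every number field if one knew, over all number fields, that finitely many central values can be made nonzero by a common twist of finite order with prescribed local behaviour at finitely many places. Two odd ranks over a totally real field are excluded for another reason. Their two diagonal points never lie in a chain, although critical values can exist.

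\end{document}
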